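\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\EE}{\mathbf E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\trch}{\mathrm{tr}\chi}

\begin{document}

\title[Defects of rough extensions]{Ricci and Killing defects of rough
extensions and strong cosmic censorship in spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C75, 35Q76}

\begin{abstract}
We prove Christodoulou's formulation of strong cosmic censorship for two
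spherically symmetric models: the gravitational collapse of a scalar field, and
the Einstein--Maxwell--scalar field system with two ends. The data may be
arbitrarily large, and the extensions which we exclude need not have any
symmetry. The main step shows that no extension with $L^p$ connection, $p>1$,
can be attached along a boundary where the area radius vanishes. This step uses
neither the field equations nor any asymptotics.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the strong cosmic censorship conjecture for
spherically symmetric solutions of the system
\begin{equation}\label{EMS}
\EE(g)=2\big(T^{\rm sf}+T^{\rm em}\big),\qquad \square_g\phi=0,\qquad
dF=d{*F}=0 .
\end{equation}
Here $\EE=\mathrm{Ric}-\frac12Rg$ is the Einstein tensor and
\[
T^{\rm sf}_{\mu\nu}=\pr_\mu\phi\,\pr_\nu\phi
-\tfrac12 g_{\mu\nu}\pr^\alpha\phi\,\pr_\alpha\phi,\qquad
T^{\rm em}_{\mu\nu}=F_{\mu\alpha}F_\nu{}^{\alpha}
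-\tfrac14 g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}.
\]
Most of the argument applies to the following larger class of spacetimes.

\begin{definition}\label{defsym}
A \emph{spherically symmetric spacetime} is a smooth connected $4$-manifold $M$
with a continuous, time oriented, globally hyperbolic metric $g$ and a smooth
isometric action of $SO(3)$, such that the following hold.
\begin{itemize}
\item There are bounded, continuous, invariant functions $u,v$, strictly
increasing along future timelike curves, which map the orbit space
homeomorphically onto a set $\QQ\subset\R^2$, the Penrose diagram.
\item The set of fixed points, called the centre, is empty or a timelike curve.
Away from it there are $C^1$ coordinates $(u,v,\omega)$, $\omega\in\mathbb S^2$,
in which the group rotates $\omega$ and
\begin{equation}\label{metric}
g=-\Om^2\,du\,dv+r^2d\sigma_{\mathbb S^2},\qquad \Om,\,r>0 .
\end{equation}
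\end{itemize}
We set $r=0$ on the centre. The \emph{future boundary} of $\QQ$ is the set of
limits of $(u,v)$, along future timelike curves, which do not belong to $\QQ$.
\end{definition}

A \emph{future extension} of $(M,g)$ is a smooth isometric embedding into a
$4$-manifold $\widetilde M$ with a continuous Lorentzian metric, still denoted
by $g$, in which some future directed timelike curve of $M$ continues as a
timelike curve of $\widetilde M$ to a point outside $M$. We consider future
extensions which satisfy, for some $p>1$, the

\medskip\noindent
{\bf Extension Hypothesis:}
\begin{equation}\label{hyp}
g\in C^0\cap W^{1,p}_{\rm loc}(\widetilde M).
\end{equation}
In Christodoulou's formulation \cite{C4}, strong cosmic censorship asserts that
the maximal development of generic data has no such extension with $p=2$. This
is the regularity at which curvature still makes sense as a distribution
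\cite{GT}, so the conjecture excludes every continuation as a weak solution in
that class.

There are two classical large data theories for \eqref{EMS}. For $F=0$ and a
regular centre, Christodoulou \cite{C1,C2,C3} showed that a generic solution
either disperses or forms a black hole which ends at a singularity where $r=0$.
For charged data with two ends, the metric extends continuously across a Cauchy
horizon, by work which begins with Dafermos \cite{D1,D2}. Luk and Oh
\cite{LO1,LO2} proved that generically it has no $C^2$ extension.

Below $C^2$ one can no longer appeal to pointwise values of the curvature.
Sbierski proved that the Schwarzschild spacetime has no continuous extension
\cite{S1}, and that the solutions of Luk and Oh which are \emph{close to
Reissner--Nordstr\"om} have no Lipschitz extension \cite{S3}. Cameron and
Sbierski \cite{CS} exclude \eqref{hyp} across a spherically symmetric weak null
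singularity, for extensions which \emph{respect the symmetry}. For vacuum
solutions near Kerr, Lipschitz inextendibility is treated in \cite{S4,Gu,LS},
and the preprint \cite{O} obtains generic inextendibility with $p=2$. To our
knowledge, Christodoulou's formulation has remained open in both of the large
data theories above. One obstacle is that the boundary may contain pieces about
which very little is known. Examples are the first singular point on the
centre, and the set $\{r=0\}$ in the charged case.

One step of our argument, in the charged case, is adapted from Klainerman and Rodnianski \cite{KR}. They rescale a
rough Einstein metric and replace it by its low frequency part. The Einstein
equations then fail by a \emph{defect}, made of commutators and quadratic terms.
The estimate they need is not available for the whole defect. It holds for the
component obtained by contracting twice with the tangent to a light ray, because
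this contraction turns the dangerous derivatives into tangential ones. That
component controls the expansion $\trch$ through a transport equation.

Our main step concerns the Killing equation, where a similar contraction appears. On a small
ball near the boundary of $M$, the low frequency part of $g$ is a constant
metric, for which a Killing field $K$ of $g$ has a defect of size
$|\pr g||K|$. This cannot be estimated, since nothing is known about the size of
$K$ in the coordinates of the extension. After two contractions with a direction
$\xi$, however, the defect becomes the derivative of $K\cdot\xi$ along $\xi$.
Truncating $K\cdot\xi$ and averaging over $\xi$ then removes the factor $|K|$.
It follows that the symmetries of $M$ reach the boundary of the extension.
In the charged case we also estimate the Ricci defect itself. This bounds the energy density,
and hence $\trch$, near the boundary. We obtain the following results.

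\begin{theorem}\label{thmA}
Let $(M,g)$ be a spherically symmetric spacetime. Assume that at each point of
the future boundary of $\QQ$, with at most countably many exceptions, $r$ tends
to $0$ or to $\infty$. Then $(M,g)$ has no future extension satisfying
\eqref{hyp}, for any $p>1$.
\end{theorem}

\begin{theorem}\label{thmB}
Consider spherically symmetric, asymptotically flat data for \eqref{EMS} with
$F=0$ and a regular centre, which are generic in the sense of \cite{C3}. Their
maximal future development has no future extension satisfying \eqref{hyp}, for
any $p>1$.
\end{theorem}

\begin{theorem}\label{thmC}
Consider smooth, spherically symmetric, future admissible data for \eqref{EMS}
with two asymptotically flat ends and nonzero charge, which are generic in the
sense of \cite{LO1,LO2}. Their maximal future development has no future
extension satisfying \eqref{hyp} with $p=2$.
\end{theorem}

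The generic sets and the structure of the corresponding solutions are taken from
the works cited. What we use of them is stated in Section \ref{background}. We
do not decide whether Theorem \ref{thmB} holds for extensions which are merely
continuous.

The idea of following Killing fields to the boundary of an extension is due to
Dafermos and Rendall \cite{DR}. They treat $C^2$ metrics, where it is enough to
integrate the equation $\nabla^2K=\mathrm{Riem}\cdot K$. The truncation of
$K\cdot\xi$ along lines comes from Dal Maso's theory of functions of bounded
deformation \cite{DM}. Recovering a rigid motion from a well chosen simplex is a
known device in that theory; see for instance \cite{CCF}.

\section{Preliminaries}

\subsection{Background results}\label{background}
We regard a future development as a manifold without boundary by removing the
initial hypersurface. We shall use three known results.

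\begin{proposition}[{\cite[Proposition 2.2]{S2}}]\label{chart}
Let $\widetilde M$ be a future extension of a globally hyperbolic spacetime $M$
with continuous metric. For each $\delta>0$ there are a chart $I\times O'$ of
$\widetilde M$, with $I$ an interval and $O'\subset\R^3$ a cube, and a Lipschitz
function $f:O'\to I$ with the following properties. The components of $g$ differ
from those of the Minkowski metric by less than $\delta$. The set
\[
U=\{z=(z^0,\bar z)\in I\times O':\ z^0<f(\bar z)\}
\]
lies in $M$, and $\pr_0$ is future directed there. The graph of $f$ is disjoint
from $M$ and achronal in the chart.
\end{proposition}

\begin{proposition}[\cite{C1,C2,C3}; see also \cite{Ko}]\label{chr}
Let $F=0$. Outside an exceptional set of positive codimension in Christodoulou's
space of absolutely continuous data, the maximal future development is a
spherically symmetric spacetime with the following property. Apart from finitely
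many points, the future boundary of $\QQ$ consists of null infinity, where
$r\to\infty$, and a possibly empty singular boundary, where $r\to0$.
\end{proposition}

\begin{proposition}[{\cite[Sections 3--5]{LO1}, \cite{LO2}}]\label{lukoh}
Among the future admissible data with two ends and nonzero charge there is a
set, open in a weighted $C^1$ topology and dense in a weighted $C^\infty$
topology, whose developments have the following properties.
\begin{enumerate}
\item Apart from finitely many points, the future boundary of $\QQ$ consists of
null infinity, where $r\to\infty$, a possibly empty achronal set, where
$r\to0$, and two open null segments, the Cauchy horizons.
\item Consider either Cauchy horizon. After exchanging $u,v$ if necessary and
reparametrizing $v$, it lies on $\{v=0\}$, and $r,\Om$ extend to it as positive
continuous functions.
\item In these coordinates there is an $m$ such that, on every ray $u=u_0$ in
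the black hole which is close enough to the event horizon,
\begin{equation}\label{lower}
\int^0|v|\,\big|\log|v|\big|^m\,(\pr_v\phi)^2(u_0,v)\,dv=\infty .
\end{equation}
\end{enumerate}
\end{proposition}

In \cite{LO1} the lower bound \eqref{lower} is expressed in an
Eddington--Finkelstein advanced time, which is an affine function of $\log|v|$.

\subsection{Set-up}
From now on we fix a future extension satisfying \eqref{hyp}, where we may
assume $p\le2$, and a chart as in Proposition \ref{chart}. We take $\delta$ so
small that every nonzero vector with $\xi^0\ge2|\bar\xi|$ is timelike. Then $f$
is $2$-Lipschitz. Norms, balls, dot products and measures in the chart are
Euclidean.

Fix a ball $O\Subset O'$. Choose $s_0>0$ so that the $10s_0$-neighbourhood $\NN$
of the graph of $f|_O$ is relatively compact in the chart. For $x\in O$ put
\[
q_x=(f(x),x),\qquad \ell_x=\{q_x-s\,\pr_0:\ 0<s\le s_0\}.
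\]
We call $\ell_x$ a \emph{vertical line} and $s$ the \emph{depth}. The functions
$u,v$ are bounded and increase along $\ell_x$, so $(u,v)$ has a limit $\pi(x)$
as $s\to0$. This limit lies on the future boundary of $\QQ$. Indeed, if it were
in $\QQ$ then, the orbits being compact, $\ell_x$ would accumulate as $s\to0$ at
a point of $M$. But $\ell_x$ converges to $q_x\notin M$.

For $z\in\ell_x\cup\{q_x\}$ and $2^{-j}\le s_0$ we define the balls
\begin{equation}\label{balls}
B_j(z)=z+2^{-j}B_*,\qquad B_*=\{y:\ |y+\pr_0|<\tfrac25\}.
\end{equation}
Since $\frac25<\frac1{\sqrt5}$, their closures lie in $U\cap\NN$.

\begin{definition}
Two balls are \emph{adjacent} if their radii differ by a factor of at most $2$
and their intersection contains a ball whose radius is $\frac18$ of the larger
one.
\end{definition}

The balls $B_j(z)$ and $B_{j+1}(z)$ are adjacent. So are $B_j(z)$ and $B_j(z')$
when $|z-z'|\le2^{-j-1}$.

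\subsection{Error terms}
Let $\gamma=\big(\sum(\Gamma^\la_{\mu\nu})^2\big)^{1/2}\in L^p(\NN)$, where
$\Gamma$ denotes the Christoffel symbols of $g$ in the chart. For a ball $B$ of
radius $\rho$ we set
\[
\ep(B)=\rho^{-3}\int_B\gamma .
\]
This is the $L^1$ norm of the connection after $B$ has been rescaled to unit
size.

\begin{lemma}\label{errors}
Let $\alpha=\frac{p-1}{2p}$. There is a measurable function $\Lambda$ on $O$,
finite almost everywhere, such that
\[
\ep(B_j(z))\le\Lambda(x)\,2^{-\alpha j}\qquad
\text{for all }z\in\ell_x\cup\{q_x\},\quad 2^{-j}\le s_0 .
\]
\end{lemma}

\begin{proof}
Put $\theta=\frac{p-1}2$ and
$w(x)=\int_\NN\gamma(y)^p|\bar y-x|^{\theta-3}dy$. By Fubini's theorem,
$w\in L^1(O)$. On $B_j(z)$ we have $|\bar y-x|\le2^{-j}$, so that
$\int_{B_j(z)}\gamma^p\le w(x)2^{-j(3-\theta)}$. H\"older's inequality gives
\[
\ep(B_j(z))\les 2^{3j}\,2^{-4j(1-\frac1p)}\,2^{-j\frac{3-\theta}p}\,w(x)^{\frac1p}
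=2^{-\alpha j}w(x)^{\frac1p}.\qedhere
\]
\end{proof}

\section{Killing condition}\label{killing}

In this section $K$ is a smooth Killing field of $M$ whose zero set has measure
zero. Spherical symmetry plays no role here, and implicit constants depend only
on $p$. We identify $K$ with the list of its covariant components $K_\mu$ in the
chart. These belong to $C^0\cap W^{1,p}_{\rm loc}(U)$ and satisfy
\begin{equation}\label{kdefect}
\pr_\mu K_\nu+\pr_\nu K_\mu=2\Gamma^\la_{\mu\nu}K_\la .
\end{equation}
The left hand side is the Killing operator of any constant metric, and we call
the right hand side the \emph{Killing defect}. The fields without defect are the
\emph{rigid fields}
\[
R(y)=b+Ay,\qquad A_{\mu\nu}=-A_{\nu\mu}.
\]
We write $\|R\|_B=\sup_B|R|$.

\subsection{The tangential component of the defect}
The point of the next estimate is that its right hand side does not involve $K$.

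\begin{lemma}\label{tangential}
Suppose that \eqref{kdefect} holds near the closure of a ball $B$ of radius $1$.
For $N>0$ let $\Theta(t)=\arctan(t/N)$ and
\[
d(y,y')=\big|\Theta\big(K(y')\cdot(y'-y)\big)-\Theta\big(K(y)\cdot(y'-y)\big)\big| .
\]
Then, uniformly in $N$ and $K$,
\[
\int_B\int_B d(y,y')\,dy\,dy'\les\ep(B).
\]
\end{lemma}

\begin{proof}
Contract \eqref{kdefect} with $\xi^\mu\xi^\nu$, where $\xi$ is a constant vector
with $|\xi|\le2$. This gives
\[
\big|\xi\cdot\pr\,\Theta(K\cdot\xi)\big|\le4\gamma\,|K|\,\Theta'(K\cdot\xi).
\]
Write $y'=y+\xi$ and integrate along the segment from $y$ to $y'$. Since $B$ is
convex,
\[
\int_B\int_B d\le 4\int_B\gamma(z)\int_{|\xi|\le2}|K(z)|\,
\Theta'\big(K(z)\cdot\xi\big)\,d\xi\,dz .
\]
In the inner integral, integrate first in the direction of $K(z)$. The result is
at most $\int_\R\Theta'=\pi$, and the other three variables range over a bounded
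set.
\end{proof}

\begin{lemma}\label{rigid}
There are absolute constants $c,C>0$ with the following property. For each ball
$B\Subset U$ with $\ep(B)\le c/4$ there is a rigid field $R_B\ne0$ such that,
for all $\sigma\in(0,1)$ with $\ep(B)\le c\sigma$,
\begin{equation}\label{weak}
\Big|\Big\{y\in B:\ |K(y)-R_B(y)|>C\sigma^{-1}\ep(B)\,\|R_B\|_B\Big\}\Big|
\le\sigma|B| .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may assume that $B$ has radius $1$. Write $\ep=\ep(B)$. Let $N$ be
a median of $|K|$ on $B$, so that each of the sets $\{|K|\le N\}$ and
$\{|K|\ge N\}$ fills at least half of $B$. Since $K\neq0$ almost everywhere,
$N>0$. We use Lemma \ref{tangential} with this $N$.

\medskip\noindent{\em Step 1}\quad Choice of a simplex.

By Chebyshev's inequality, for a large absolute constant $C_1$ the set
\[
S=\Big\{y\in B:\ |K(y)|\le N,\ \int_Bd(y,y')\,dy'\le C_1\ep\Big\}
\]
has measure at least $|B|/4$. Consider tuples $(y_0,\dots,y_4)\in B^5$. Those
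which span a simplex of volume less than $c_1$ have measure at most
$\frac13(|B|/4)^5$, if $c_1$ is small. The same holds for those with
$d(y_i,y_k)>C_2\ep$ for some $i,k$, if $C_2$ is large. We fix a tuple in $S^5$
which is of neither kind.

Since $|K(y_i)\cdot(y-y_i)|\le2N$ and $\arctan2+\frac1{10}<\frac\pi2$, we can
remove the truncation. For $y\in B$,
\begin{equation}\label{untrunc}
d(y_i,y)\le\tfrac1{10}\quad\Longrightarrow\quad
\big|\big(K(y)-K(y_i)\big)\cdot(y-y_i)\big|\les N\,d(y_i,y).
\end{equation}

\medskip\noindent{\em Step 2}\quad Construction of $R_B$.

Let $y\mapsto b+Ty$ be the affine map which agrees with $K$ at the five points
$y_i$. By \eqref{untrunc}, $|T\xi\cdot\xi|\les N\ep$ for every edge $\xi$ of the
simplex. The edges issuing from $y_0$ form a basis with bounded inverse, and
their differences are also edges. By polarization, the symmetric part of $T$ is
$O(N\ep)$. Discarding it we obtain a rigid field $R=R_B$ with
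$|K(y_i)-R(y_i)|\les N\ep$.

A rigid field satisfies $(R(y)-R(y_i))\cdot(y-y_i)=0$. Therefore
\[
\big(K(y)-R(y)\big)\cdot(y-y_i)=\big(K(y)-K(y_i)\big)\cdot(y-y_i)+O(N\ep).
\]
The differences of the five vectors $y-y_i$ are the edges of the simplex. Hence
\eqref{untrunc} gives
\[
|K(y)-R(y)|\les N\Big(\ep+\sum_id(y_i,y)\Big)\qquad\text{whenever }
\sum_id(y_i,y)\le\tfrac1{10}.
\]
As $y_i\in S$, the sum is $O(\ep/\sigma)$ outside a set of measure $\sigma|B|$.
If $\ep\le c\sigma$ with $c$ small, we conclude that $|K-R|\les N\ep/\sigma$
outside this set.

Finally take $\sigma=\frac14$. For $c$ small there is then a point at which
$|K|\ge N$ and $|K-R|\le N/2$. Thus $N\le2\|R\|_B$, which proves both $R\ne0$
and \eqref{weak}.
\end{proof}

\begin{lemma}\label{adjacent}
Let $B,B'\Subset U$ be adjacent, with $\ep(B),\ep(B')\le\ep$. If $\ep$ is
smaller than an absolute constant, then
$\|R_B-R_{B'}\|_{B}\les\ep\,\|R_B\|_B$.
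\end{lemma}

\begin{proof}
Apply \eqref{weak} to both balls, with an absolute $\sigma$ so small that the
exceptional sets cover at most half of $B\cap B'$. On the other half,
\[
|R_B-R_{B'}|\les\ep\big(\|R_B\|_B+\|R_{B'}\|_{B'}\big).
\]
The supremum of an affine map over a fixed dilate of $B$ is controlled by its
supremum over any subset of $B$ of comparable measure. So the same bound holds
on $B\cup B'$. For small $\ep$ the triangle inequality allows us to absorb the
term $\|R_{B'}\|_{B'}$.
\end{proof}

\subsection{Summation over dyadic scales}

\begin{proposition}\label{trace}
Let $\Lambda(x)<\infty$ and $q=q_x$.
\begin{enumerate}
\item $K$ has a finite limit $K(q)$ along $\ell_x$. Moreover
$K(q+2^{-j}y)\to K(q)$ in measure for $y\in B_*$.
\item If $K(q)=0$, there is an antisymmetric matrix $A\ne0$ such that
$2^jK(q+2^{-j}y)\to Ay$ in measure for $y\in B_*$.
\end{enumerate}
In addition, $K(q_x)\ne0$ for almost every $x\in O$.
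\end{proposition}

\begin{proof}
Fix a positive number $\Lambda_0\ge\Lambda(x)$ and put
$\delta_j=\Lambda_02^{-\alpha j}$. We consider only those $j$ for which
$\delta_j$ is small.

\medskip\noindent{\em Step 1}\quad The chain of balls below a point.

Let $z\in\ell_x\cup\{q\}$ and write
\[
R_{B_j(z)}(y)=b_j+A_j(y-z),\qquad
N_j=|b_j|+2^{-j}|A_j|\approx\|R_{B_j(z)}\|_{B_j(z)} .
\]
By Lemmas \ref{errors} and \ref{adjacent},
\begin{equation}\label{rec}
|b_{j+1}-b_j|+2^{-j}|A_{j+1}-A_j|\les\delta_jN_j .
\end{equation}
Thus $N_{j+1}\le(1+C\delta_j)N_j$, and $N_i\les N_j$ for $i\ge j$. It follows
that $b_j$ converges to a limit $b_\infty$, with
\begin{equation}\label{tail}
|b_\infty-b_j|\les\delta_jN_j .
\end{equation}
The numbers $a_j=2^{-j}|A_j|$ satisfy $a_{j+1}\le\frac12a_j+C\delta_jN_j$, so
they tend to zero. By \eqref{weak} with $\sigma=\delta_j^{1/2}$,
\begin{equation}\label{inmeasure}
N_j^{-1}\Big(K(z+2^{-j}y)-b_j-2^{-j}A_jy\Big)\longrightarrow0\qquad
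\text{in measure on }B_* .
\end{equation}
In particular $K(z+2^{-j}y)\to b_\infty$ in measure. If $z\in\ell_x$, then
$b_\infty=K(z)$ by continuity. If $z=q$, we define $K(q)=b_\infty$.

\medskip\noindent{\em Step 2}\quad Comparison of two chains.

From now on $b_j,A_j,N_j$ refer to $z=q$. Let $z'\in\ell_{x'}\cup\{q_{x'}\}$,
where $\Lambda(x')\le\Lambda_0$, and suppose that
$2^{-k-2}<|z'-q|\le2^{-k-1}$. The balls $B_k(q)$ and $B_k(z')$ are adjacent.
Lemma \ref{adjacent}, together with \eqref{tail} for the chain below $z'$,
yields
\begin{equation}\label{twochains}
\big|K(z')-b_k-A_k(z'-q)\big|\les\delta_kN_k .
\end{equation}
Taking $x'=x$ and $k\to\infty$ we find that $K\to K(q)$ along $\ell_x$. This
proves (1).

\medskip\noindent{\em Step 3}\quad Zeros are simple.

Suppose that $K(q)=0$. Then \eqref{tail} gives
$|b_j|\les\delta_j2^{-j}|A_j|$, so that $N_j\approx2^{-j}|A_j|$. In particular
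$A_j\ne0$. Now \eqref{rec} becomes $|A_{j+1}-A_j|\les\delta_j|A_j|$. Since
$\sum\delta_j<\infty$, the matrices $A_j$ converge to a nonzero limit $A$. In
view of \eqref{inmeasure}, this proves (2).

\medskip\noindent{\em Step 4}\quad Zeros are rare.

Let $x$ belong to the measurable set
$Z=\{x':\Lambda(x')\le\Lambda_0,\ K(q_{x'})=0\}$. By \eqref{twochains} and
Step 3,
\[
|A(q_{x'}-q_x)|=o(|x'-x|)\qquad\text{as }x'\to x,\ x'\in Z .
\]
A nonzero antisymmetric matrix has rank at least two, so the projection of
$\ker A$ to $\R^3$ lies in a plane. The vector $x'-x$ is within $o(|x'-x|)$ of
that plane. Thus $Z$ has density zero at each of its points, and $|Z|=0$. Since
$\Lambda_0$ is arbitrary, the last assertion follows.
\end{proof}

\section{Reduction to the Cauchy horizon}

We now apply Proposition \ref{trace} to the rotation fields. For $a\in\R^3$ let
$K_{(a)}$ be the generator of the rotations about $a$. It depends linearly on
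$a$, and for $a\ne0$ its zero set has measure zero. We have
\begin{equation}\label{gram}
g(K_{(a)},K_{(a')})=r^2\big(a\cdot a'-(a\cdot\omega)(a'\cdot\omega)\big).
\end{equation}
Given an orthonormal basis of $\R^3$, we denote the corresponding fields by
$K_{(1)},K_{(2)},K_{(3)}$. They are tangent to the orbits, so
\begin{equation}\label{wedge}
K_{(1)}\wedge K_{(2)}\wedge K_{(3)}=0 .
\end{equation}

\begin{proposition}\label{reduction}
Let $(M,g)$ be a spherically symmetric spacetime.
\begin{enumerate}
\item Along almost every vertical line the rotation fields have finite limits,
and $r$ has a limit in $(0,\infty)$.
\item For every point $(u_*,v_*)\in\R^2$, the set $\pi^{-1}(u_*,v_*)$ has
measure zero.
\end{enumerate}
\end{proposition}

\subsection{The area radius}
We prove (1). Let $\Lambda(x)<\infty$ and $q=q_x$. All rotation fields converge
along $\ell_x$, and $g$ is continuous at $q$. Hence
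$r^2=\frac12\sum_ig(K_{(i)},K_{(i)})$ has a finite limit $r(q)^2$. By the last
assertion of Proposition \ref{trace}, we may assume that the linear map
$a\mapsto K_{(a)}(q)$ is not zero. We suppose that $r(q)=0$ and derive a
contradiction.

By \eqref{gram}, the metric vanishes identically on the image of this map. In
Lorentzian signature the image must therefore be a null line. We choose the
orthonormal basis so that
\[
K_{(1)}(q)=\zeta\ne0\ \text{ is null},\qquad K_{(2)}(q)=K_{(3)}(q)=0 .
\]
Let $A_{(2)},A_{(3)}$ be the matrices given by Proposition \ref{trace}(2). They
are linearly independent, because that statement applies to every nontrivial
combination of $K_{(2)}$ and $K_{(3)}$.

From \eqref{gram},
\[
r^2\le g(K_{(2)},K_{(2)})+g(K_{(3)},K_{(3)}),\qquad
|g(K_{(1)},K_{(i)})|\le r^2 .
\]
We evaluate these at $q+2^{-j}y$, $y\in B_*$. The first inequality shows that
$2^jr^2\to0$ in measure. Multiply the second by $2^j$ and \eqref{wedge} by
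$2^{2j}$, and let $j\to\infty$. We obtain
\begin{equation}\label{alg}
g_q^{-1}(\zeta,A_{(i)}y)=0\quad(i=2,3),\qquad
\zeta\wedge A_{(2)}y\wedge A_{(3)}y=0 .
\end{equation}
These identities are polynomial in $y$, so they hold for all $y\in\R^4$.

Take a null frame $e_1,e_2,e_3,e_4$ at $q$, with $e_4$ the vector dual to
$\zeta$, and regard $A_{(i)}$ as a two-form. The first identity in \eqref{alg}
says that $A_{(i)}(e_4,\cdot)=0$. Thus $A_{(i)}$ is determined by
\[
\mu_i=A_{(i)}(e_1,e_2)\in\R,\qquad
\beta_i=\big(A_{(i)}(e_1,e_3),A_{(i)}(e_2,e_3)\big)\in\R^2 .
\]
Write $y=\sum y^ke_k$ and $y^\perp=(y^2,-y^1)$. We have $\zeta(e_3)\ne0$ and
$\zeta(e_1)=\zeta(e_2)=0$. Evaluating the second identity in \eqref{alg} on
$(e_3,e_1,e_2)$ therefore gives
\[
\det\big(\mu_2y^\perp+y^3\beta_2,\ \mu_3y^\perp+y^3\beta_3\big)=0
\qquad\text{for all }y .
\]
Passing to another basis of the span of $A_{(2)},A_{(3)}$, we may assume that
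$\mu_3=0$, and then $\beta_3\ne0$. The terms linear in $y^3$ give $\mu_2=0$. The
quadratic term gives $\det(\beta_2,\beta_3)=0$. So $A_{(2)}$ and $A_{(3)}$ are
linearly dependent, a contradiction. This proves (1).

\subsection{Single points of the Penrose diagram}
We prove (2). Away from the centre define the covectors
\[
\nu=\frac{du}{\pr_0u},\qquad\underline\nu=\frac{dv}{\pr_0v}.
\]
They are the two null covectors which annihilate the tangent plane of the orbit
and take the value $1$ on $\pr_0$.

\medskip\noindent{\em Step 1}\quad $\nu$ and $\underline\nu$ have distinct
limits along almost every vertical line.

Take a line as in (1). The Gram matrix \eqref{gram} has eigenvalues $r^2,r^2,0$,
so its limit is nonnegative and of rank two. Hence there are two rotation fields
whose limits span a spacelike plane, and the tangent planes of the orbits
converge to this plane. The unordered pair $\{\nu,\underline\nu\}$ converges to
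its two normalized null conormals, which are distinct. Since $\nu$ and
$\underline\nu$ are continuous near the end of the line, each of them converges.
We denote the limits by $\nu(q_x)\ne\underline\nu(q_x)$.

\medskip\noindent{\em Step 2}\quad If $\pi=(u_*,v_*)$ on a compact set
$E\subset O$, then $\nu(q_x)=dz^0-df(x)$ for almost every $x\in E$.

The continuous function $u(q_x-s_0\pr_0)$ has a maximum $c_0<u_*$ on $E$. Choose
$c_i\nearrow u_*$ with $c_i>c_0$. For $x\in E$, the line $\ell_x$ meets
$\{u=c_i\}$ at exactly one point, of depth $h_i(x)$.

The function $f-h_i$ is $2$-Lipschitz on $E$. Otherwise two points of
$\{u=c_i\}$ would be joined by a timelike segment in $U$. Also $h_i$ decreases
to zero on $E$, and the convergence is uniform by Dini's theorem. Extend $h_i$
to a $4$-Lipschitz function on $\R^3$ with the same supremum norm. Then
$dh_i\to0$ weakly-$*$ in $L^\infty$.

Let $x$ be a density point of $E$ at which $f$ and all the $h_i$ are
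differentiable, and to which Step 1 applies. Differentiating the identity
$u(f(x')-h_i(x'),x')=c_i$ along $E$ we find, for large $i$,
\[
dz^0-df(x)+dh_i(x)=\nu\big(q_x-h_i(x)\pr_0\big)\longrightarrow\nu(q_x).
\]
So the bounded sequence $dh_i$ converges almost everywhere on $E$. Its limit
must agree with the weak limit, which is zero.

\medskip\noindent{\em Step 3}\quad Conclusion.

The same argument for $v$ gives $\underline\nu(q_x)=dz^0-df(x)$ almost
everywhere on $E$. By Step 1, $|E|=0$. The map $\pi$ is Borel, being a pointwise
limit of continuous maps, so (2) follows by inner regularity. \qed

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
Suppose that a spacetime as in Theorem \ref{thmA} has a future extension
satisfying \eqref{hyp}. By Proposition \ref{reduction}(2), for almost every $x$
the point $\pi(x)$ is not one of the countably many exceptions. Hence $r$ tends
to $0$ or $\infty$ along almost every vertical line. This contradicts
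Proposition \ref{reduction}(1) and proves Theorem \ref{thmA}. Theorem \ref{thmB}
follows from it and Proposition \ref{chr}. \qed

\begin{remark}\label{onCH}
In the setting of Theorem \ref{thmC}, the same reasoning and Proposition
\ref{lukoh}(1) show that almost every vertical line ends on one of the two open
Cauchy horizons. It remains to exclude this.
\end{remark}

\section{The structure of the Ricci defect}

In this section $p=2$ and $g$ is smooth on $M$. No symmetry is assumed. Implicit
constants may depend on the chart and on $\|\pr g\|_{L^2(\NN)}$.

Fix a smooth function $\psi\ge0$ with integral one, supported in the unit ball
of $\R^4$. For $\la\ge s_0^{-1}$ let $P$ be convolution with
$\psi_\la=\la^4\psi(\la\,\cdot)$. The metric
\[
H=Pg
\]
plays the role of the microlocalized metric of \cite{KR}. We use a nonnegative
kernel, rather than a Littlewood--Paley projection, in order to keep the sign of
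the energy density. Let $\NN'$ be the $5s_0$-neighbourhood of the graph of
$f|_O$.

\begin{lemma}\label{rdefect}
Uniformly in $\la$,
\[
\|\EE_{00}(H)-P\,\EE_{00}(g)\|_{L^1(\NN')}\les1 .
\]
\end{lemma}

\begin{proof}
In coordinates we have, schematically,
\begin{equation}\label{divform}
\EE_{00}(g)=\pr\big(a(g)\,\pr g\big)+b(g)\,\pr g\,\pr g ,
\end{equation}
with $a,b$ smooth near the Minkowski metric. This also defines $\EE_{00}(g)$ as
a distribution on $\NN$. The quadratic terms of $g$ and of $H$ are bounded in
$L^1$. What remains of the defect is $\pr J$, where $J$ is the commutator
\[
J(z)=\big(a(H)\,P\pr g-P(a(g)\,\pr g)\big)(z)
=\int\psi_\la(z-y)\big(a(H(z))-a(g(y))\big)\,\pr g(y)\,dy .
\]
Let $D_z$ be the ball of radius $\la^{-1}$ about $z$. By the Cauchy--Schwarz and
Poincar\'e inequalities on $D_z$,
\[
|\pr J(z)|\les\la^4\int_{D_z}\big(\la\,|H(z)-g(y)|+|\pr H(z)|\big)\,|\pr g(y)|\,dy
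\les\la^4\int_{D_z}|\pr g|^2 .
\]
Integration in $z$ completes the proof.
\end{proof}

\begin{proposition}\label{energy}
Assume that $\EE(X,X)\ge0$ for all timelike vectors $X$ of $M$. Then for every
$\beta>\frac12$ and almost every $x\in O$,
\[
\int_0^{s_0}s^\beta\,\EE_{00}(g)(q_x-s\pr_0)\,ds<\infty .
\]
\end{proposition}

\begin{proof}
For $s\le s_0$ let $\Sigma_s$ be the set of points of the vertical lines with
depth in $[s/2,s]$. Put $\la=20/s$, and let $\Sigma_s'$ be the
$\la^{-1}$-neighbourhood of $\Sigma_s$. Then $|\Sigma'_s|\les s$. The
$\la^{-1}$-neighbourhood of $\Sigma_s'$ still lies in $U$, where
$\EE_{00}(g)\ge0$. Since $\psi\ge0$, Lemma \ref{rdefect} and \eqref{divform}
give
\begin{align*}
\int_{\Sigma_s}\EE_{00}(g)\le\int_{\Sigma_s'}P\,\EE_{00}(g)
&\les1+\int_{\Sigma'_s}\big(|\pr^2H|+|\pr H|^2\big)\\
&\les1+s^{\frac12}\,\la\,\|\pr g\|_{L^2(\NN)}\les s^{-\frac12}.
\end{align*}
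Multiply by $s^\beta$, sum over $s=2^{-j}s_0$, and apply Fubini's theorem.
\end{proof}

\section{Estimates for $\trch$}

We now prove Theorem \ref{thmC}. Suppose that the development has a future
extension satisfying \eqref{hyp} with $p=2$. For the metric \eqref{metric}, the
equations \eqref{EMS} imply
\begin{align}
\pr_u(r\pr_vr)=\pr_v(r\pr_ur)&=-\frac{\Om^2}4\Big(1-\frac{\mathbf e^2}{r^2}\Big),
\label{wave}\\
\pr_v\big(\Om^{-2}\pr_vr\big)&=-r\,\Om^{-2}(\pr_v\phi)^2,\label{ray}
\end{align}
where the constant $\mathbf e$ is the charge. Both energy-momentum tensors are
nonnegative on timelike vectors, so Proposition \ref{energy} applies.

\subsection{Choice of a vertical line}
Almost every vertical line has all of the following properties:
\begin{itemize}
\item it ends on an open Cauchy horizon, by Remark \ref{onCH};
\item it satisfies Proposition \ref{reduction}(1);
\item it satisfies Proposition \ref{energy} with $\beta=\frac34$;
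\item $|\pr g|$ is integrable along it, by Fubini's theorem.
\end{itemize}
We fix such a line $\ell$. From now on constants may depend on $\ell$ and on the
solution.

We use the coordinates of Proposition \ref{lukoh}(2), in which $\ell$ ends at a
point $(u_1,0)$. Choose $u_0<u_1$ for which \eqref{lower} holds. For $v_0<0$
close to zero, the rectangle $\mathcal R=[u_0,u_1]\times[v_0,0)$ lies in $\QQ$,
and $r,\Om$ are bounded above and below on it by positive constants. We shorten
$\ell$ so that it projects into $\mathcal R$. Integrating \eqref{wave} in each
variable we obtain, on $\mathcal R$,
\begin{equation}\label{transfer}
|\pr_ur|\les1,\qquad |\pr_vr(u_0,v)|\les1+|\pr_vr(u,v)| .
\end{equation}

Let $X=(-g_{00})^{-1/2}\pr_0$ be the unit tangent of $\ell$. A dot will denote
the derivative with respect to proper time $\tau$, and we have
$d\tau\approx|ds|$. The acceleration $\kappa=g(\nabla_XX,\nabla_XX)^{1/2}$ is
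$O(|\pr g|)$, so it is integrable along $\ell$. Since $g(X,X)=-1$,
\[
W:=\Om^2\dot u\dot v=1+r^2|\dot\omega|^2=1+r^{-2}\sum_ig(K_{(i)},X)^2 .
\]
By Proposition \ref{reduction}(1), $1\le W\les1$.

\subsection{The transport equation}
Along $\ell$ consider
\[
Y=\dot v\,\pr_vr=\tfrac r2\,\trch ,
\]
where $\trch$ is the expansion of the orbits in the null direction
$L=\dot v\,\pr_v$. For the metric \eqref{metric},
\[
dv(\nabla_XX)=\ddot v+\dot v^2\,\pr_v\log\Om^2+2\Om^{-2}r\,\pr_ur\,|\dot\omega|^2 .
\]
We insert this, \eqref{wave} and \eqref{ray} into
$\dot Y=\ddot v\,\pr_vr+\dot v^2\pr_v^2r+\dot u\dot v\,\pr_u\pr_vr$. The result
is
\begin{equation}\label{transport}
\dot Y=-r(L\phi)^2-\Big(3-\frac2W\Big)\frac{\dot u\,\pr_ur}{r}\,Y
-\frac W{4r}\Big(1-\frac{\mathbf e^2}{r^2}\Big)+\pr_vr\;dv(\nabla_XX).
\end{equation}

The first term on the right is $-\frac r2\mathrm{Ric}(L,L)$. To estimate it, put
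$\underline L=\dot u\,\pr_u$. Then
\[
T^{\rm sf}(X,X)=(L\phi)^2+(\underline L\phi)^2
+2\Big(1-\frac1W\Big)L\phi\,\underline L\phi\ \ge\ \frac1W(L\phi)^2 .
\]
As $T^{\rm em}(X,X)\ge0$ and $W$ is bounded, $(L\phi)^2\les\EE_{00}(g)$.

For the last term, note that $dv$ is null and that $\nabla_XX$ is orthogonal to
$X$. Therefore $|dv(\nabla_XX)|\le\kappa\,\dot v$. Using also \eqref{transfer},
we deduce from \eqref{transport} that
\[
|\dot Y|\les1+\EE_{00}(g)+(\dot u+\kappa)\,|Y| .
\]
The function $\dot u+\kappa$ is nonnegative and integrable along $\ell$. By
Gronwall's inequality and Proposition \ref{energy}, at the point of depth $s$,
\begin{equation}\label{Ybound}
|Y|\les1+\int_s^{s_0}\EE_{00}(g)\,ds'\les s^{-\frac34}.
\end{equation}

\subsection{End of the proof of Theorem \ref{thmC}}
We parametrize the projection of $\ell$ as $v\mapsto(u(v),v)$ and denote the
corresponding depth by $s(v)$. Since $\Om^2\dot u\dot v\ge1$, the
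Cauchy--Schwarz inequality on the remaining part of $\ell$ gives
\[
s(v)\les\int(\dot u\dot v)^{\frac12}\,d\tau\le(u_1-u_0)^{\frac12}|v|^{\frac12}.
\]
Hence, by \eqref{Ybound},
\[
\int_v^0|\pr_vr(u(v'),v')|\,dv'=\int|Y|\,d\tau\les s(v)^{\frac14}\les|v|^{\frac18}.
\]
By \eqref{transfer}, the same bound holds for $\int_v^0|\pr_vr(u_0,v')|\,dv'$.

The function $\vartheta(v)=-\Om^{-2}\pr_vr(u_0,v)$ is nondecreasing, by
\eqref{ray}. So for $v$ close to zero,
\[
|v|\,\vartheta(v)\le\int_v^0\vartheta(v')\,dv'\les|v|^{\frac18}.
\]
Integrating \eqref{ray} we find
\[
\int_{v_0}^v(\pr_v\phi)^2(u_0,v')\,dv'\les\vartheta(v)-\vartheta(v_0)
\les|v|^{-\frac78}.
\]
The contribution of the interval $2^{-j-1}\le|v|\le2^{-j}$ to the integral in
\eqref{lower} is therefore $O(j^m2^{-j/8})$, and that integral converges. This
contradicts Proposition \ref{lukoh}(3) and proves Theorem \ref{thmC}. \qed

\end{document}
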